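\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\bbA}{\mathbb A}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbG}{\mathbb G}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\calC}{\mathcal C}
\newcommand{\calD}{\mathcal D}
\newcommand{\calE}{\mathcal E}
\newcommand{\calO}{\mathcal O}
\newcommand{\calS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\Div}{\on{Div}}
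\newcommand{\Eis}{\on{Eis}}
\newcommand{\End}{\on{End}}
\newcommand{\Fil}{\on{Fil}}
\newcommand{\Gal}{\on{Gal}}
\newcommand{\GL}{\on{GL}}
\newcommand{\Gr}{\on{Gr}}
\newcommand{\Hck}{\on{Hck}}
\newcommand{\Ind}{\on{Ind}}
\newcommand{\Rep}{\on{Rep}}
\newcommand{\Sat}{\on{Sat}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}

\title[Monodromy and temperedness at ramified places]{Monodromy and temperedness at ramified places over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a cuspidal automorphic representation of a reductive group over a global function field, we prove that each local component is at least as tempered as the unramified ones, and that it bounds the local monodromy of V.~Lafforgue's parameter. As an application, temperedness at one unramified place implies temperedness at every place, together with local-global compatibility including the monodromy operator.
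\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $F$ be a global function field of characteristic $p$, with ring of ad\`eles $\bbA$. By a theorem of L.~Lafforgue \cite{LL}, all local components of a unitary cuspidal representation of $\GL_n(\bbA)$ are tempered. For other groups this fails, and the failure is measured as follows. Let $G$ be a connected reductive group over $F$, let $v$ be a place, and let $\pi_v$ be an irreducible smooth representation of $G(F_v)$. By the Langlands classification, $\pi_v$ is the unique irreducible quotient of a normalized induction
\[\Ind_P^G(\tau_0\otimes|\nu|).\]
Here $P$ is a parabolic subgroup over $F_v$ with Levi factor $M$, the representation $\tau_0$ is tempered, and $\nu$ is a real combination of $F_v$-rational characters of $M$ which is strictly dominant for $P$. We view $\nu$ as a dominant real weight of the abstract Cartan torus of $G$, and call it the \emph{exponent} $\nu(\pi_v)$. It vanishes if and only if $\pi_v$ is tempered. Exponents at different places lie in the same vector space, and we write $\nu\preceq\nu'$ if $\nu'-\nu$ is a non-negative real combination of positive roots.

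Now let $\pi$ be a cuspidal automorphic representation of $G(\bbA)$, with central character of finite order. Fix a prime $\ell\neq p$ and an isomorphism $\Ql\simeq\bbC$. V.~Lafforgue \cite{VL} attaches to $\pi$ at least one semisimple parameter $\sigma:\Gal(F^s/F)\to{}^LG(\Ql)$. By the theory of weights, the exponent $\nu(\pi_u)$ is then the same at all places $u$ where $G$ and $\pi$ are unramified. Arthur's conjectures \cite{A} predict that if this common exponent is zero, then the ramified components are tempered as well. More generally, Clozel suggested that the members of an Arthur packet are at least as tempered as those of the associated $L$-packet. M\oe glin \cite{Mo} proved this for $p$-adic classical groups. Our main result is the corresponding global statement over function fields. It assumes nothing about $G$, about $p$, or about the ramification of $\pi$.

\begin{thm}\label{main}
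Let $u$ be a place where $G$ and $\pi$ are unramified. Then
\[\nu(\pi_v)\preceq\nu(\pi_u)\quad\text{for every place } v.\]
In particular, if $\pi$ is tempered at one unramified place, it is tempered at every place.
\end{thm}

This is really a statement about monodromy. Genestier--Lafforgue \cite{GL} and Li-Huerta \cite{LH} showed that the semisimplification of $\sigma$ at $v$ is the semisimple parameter $\varphi_{\pi_v}$ of $\pi_v$. But $\varphi_{\pi_v}$ depends only on the cuspidal support, so it does not distinguish the Steinberg representation from the trivial one. Gan--Harris--Sawin \cite{GHS} enriched $\varphi_{\pi_v}$ to a Weil--Deligne parameter $(\varphi_{\pi_v},N(\pi_v))$ (see \cite[Theorem B]{LH} for all $p$). Our second theorem compares $N(\pi_v)$ with the monodromy operator $N_v(\sigma)$ of $\sigma$ at $v$. Let $G^\vee$ be the dual group.

\begin{thm}\label{mono}
Let $\sigma$ be a parameter of $\pi$ and let $v$ be any place.

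(i) Let $V$ be a representation of $G^\vee$ and let $k\geq1$. If $N(\pi_v)^k=0$ on $V$, then $N_v(\sigma)^k=0$ on $V$.

(ii) If $\pi$ is tempered at one unramified place, then the Frobenius semisimple Weil--Deligne parameter of $\sigma$ at $v$ is conjugate to $(\varphi_{\pi_v},N(\pi_v))$.
\end{thm}

Neither bound is an equality in general, as the trivial representation of the unit group of a quaternion division algebra shows.

Here is how these theorems relate to earlier work. Sawin--Templier \cite{ST} and Ciubotaru--Harris \cite{CH} prove temperedness under various hypotheses, and the preprint \cite{O1} attaches nilpotent orbits to cusp forms on split semisimple groups. The conclusions of these works concern the unramified places, and Theorem \ref{main} turns each of them into a bound at all places. The results at ramified places that we know of concern generic representations. See for instance \cite{Lo} for unitary groups and \cite{O2} for split adjoint exceptional groups. We use neither genericity nor any of these results. As for monodromy, Salmon \cite{Sa} uses nearby cycles to describe the tame inertia at parahoric level in terms of two-sided cells. The bound in Theorem \ref{mono} holds at any depth and is in terms of $\pi_v$ itself. Finally, for irreducible $\sigma$ it is shown in \cite[\S3]{GHS} that $\sigma$ is pure at $v$. This gives Theorem \ref{mono}(ii) for such $\sigma$ only if $\pi_v$ is already known to be tempered.

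\begin{rmk}
One expects that $N_v(\sigma)$ lies in the closure of the orbit of $N(\pi_v)$ under the centralizer of $\varphi_{\pi_v}$. This is stronger than Theorem \ref{mono}(i), and we do not prove it for non-tempered $\pi$.
\end{rmk}

Our question about monodromy is suggested by Zhu's paper \cite{Z}, which builds on Gaitsgory \cite{Ga}. There the Satake category is specialized to a ramified place. The outcome is a monoidal functor on all of $\Rep(G^\vee)$, whose monodromy is controlled by a $\bbG_m$-action and whose effect is read off on the dual group by Tannakian arguments. A local model diagram then links this local picture to a Shimura variety. At deep level we use the Hecke functor of Fargues--Scholze \cite{FS} and the uniformization map of \cite{LH}, whose roles resemble those of the nearby cycle functor and the local model diagram. The monodromy is no longer trivial, but the attracting sets of a $\bbG_m$-action make it triangular, simultaneously for all representations of all powers of $G^\vee$. This yields a polynomial relation for every tensor that can be built equivariantly out of the restriction of $\sigma$ to $v$ (Theorem \ref{key}). We then build a particular tensor out of Frobenius and monodromy, which is nonzero by Deligne's theorem on the monodromy filtration. The relation for this tensor is the inequality of Theorem \ref{main}. For representations with Iwahori fixed vectors, a similar link between exponents and an $\mathfrak{sl}_2$-triple underlies the temperedness criterion of \cite{KL}.

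\medskip

In \S\ref{reminder} we state the results on excursion operators that we use. The local filtration is constructed in \S\ref{filtration} and transported to cusp forms in \S\ref{global}. Theorems \ref{main} and \ref{mono} are proved in \S\ref{applications}.

\medskip

\noindent{\bf Notations.} We identify $\Ql$ with $\bbC$. This fixes $\sqrt p$, absolute values and weights. We denote by $\calO$ the ring of integers of a sufficiently large finite extension of $\mathbb Q_\ell$, and by $\La$ one of the rings $\calO$, $\calO/\ell^m$, $\Ql$. We write $\Rep$ for algebraic representations on finite free $\La$-modules.

Fix a finite Galois extension $\tilde F/F$ splitting $G$, and let $\Ga$ be the Weil group of $\tilde F$. Fix a place $v$ and put $E=F_v$. Let $\tilde E$ be a completion of $\tilde F$ above $v$, with Weil group $W\subset\Ga$. Parameters restricted to $\Ga$ or $W$ take values in $G^\vee$. We fix a geometric Frobenius element $\Phi\in W$. The norm character $|\cdot|$ of $W$ is normalized so that $|\Phi|<1$.

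For a parabolic subgroup $P=MU_P$ of $G_E$, the functors $\Ind_P^G$ and $r_P$ are normalized induction and the normalized Jacquet functor, and $2\rho_P$ is the sum of the roots in $U_P$. We write $\fZ(G)$ for the Bernstein centre of $G(E)$ over $\calO$. Its involution induced by $g\mapsto g^{-1}$ is $z\mapsto z^\vee$, so that $z^\vee(\pi_v^\vee)=z(\pi_v)$.

\section{Reminders on excursion operators}\label{reminder}

We start with the formalism of \cite{VL}, and then recall its local and global instances.

\begin{dfn}
Let $\Delta$ be a group. A \emph{$\Delta$-system} is a $\La$-linear functor $H$ on $\Rep(G^\vee)$, together with an action of $\Delta^I$ on $H(V)$ for every finite set $I$ and every $V\in\Rep((G^\vee)^I)$. Here $H(V)$ is formed by restricting $V$ to the diagonal. The actions must be functorial in $V$ and compatible with restriction along maps $I\to J$ (fusion).
\end{dfn}

The elements of $I$ are called legs. By fusion, a $G^\vee$-morphism which involves only some of the legs commutes with the action of $\Delta$ on the others. A homomorphism $\sigma:\Delta\to G^\vee(\Ql)$ defines a system with $H(V)=V$.

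A \emph{datum} for $V$ is a quadruple $d=(U,a,b,\ga)$, where $U\in\Rep((G^\vee)^J)$, $\ga\in\Delta^J$, and $a:\one\to V\otimes U$ and $b:U\to\one$ are equivariant for the diagonal $G^\vee$. In every system it gives a map
\[c_d:H(\one)\xrightarrow{a}H(V\boxtimes U)\xrightarrow{(1,\ga)}H(V\boxtimes U)\xrightarrow{1\otimes b}H(V).\]
For $V=\one$ these are the excursion operators. We call $w\in V$ a \emph{covariant} of $\sigma$ if $w=f(\sigma(\ga_1),\dots,\sigma(\ga_n))$ for some $\ga_i\in\Delta$ and some regular map $f:(G^\vee)^n\to V$ which is equivariant for simultaneous conjugation. Covariants are stable under tensor products and $G^\vee$-morphisms.

\begin{lem}\label{cov}
Every covariant of $\sigma$ equals $c_d(1)$, computed in the system of $\sigma$, for some datum $d$.
\end{lem}
\begin{proof}
Put $\tilde f(g_0,\dots,g_n)=f(g_0^{-1}g_1,\dots,g_0^{-1}g_n)$. Let $U$ be the space of functions on $(G^\vee)^{n+1}$ spanned by the right translates of the coordinates of $\tilde f$. Then $a=\tilde f\in V\otimes U$ is invariant under the diagonal. The functions in $U$ are invariant under diagonal left translation, so evaluation at $1$ is an invariant form $b$. Take $\ga=(1,\ga_1,\dots,\ga_n)$.
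\end{proof}

Let $\chi_n$ be the polynomial with integer coefficients such that
\[n!\det(X-g)=\chi_n(X;\on{tr}g,\dots,\on{tr}g^n)\]
for $n\times n$ matrices $g$. The next lemma is V.~Lafforgue's form of the Cayley--Hamilton theorem \cite[\S7]{VL}. It was used locally in \cite{Ko}.

\begin{lem}\label{CH}
Let $V\in\Rep((G^\vee)^I)$ have rank $n$ and let $\delta\in\Delta^I$. Let $t_l$ be the endomorphism of $H(V)$ which creates $V\boxtimes V^*$ on new legs, applies $(\delta^l,1)$ to them, and contracts them. Then $\chi_n(\delta;t_1,\dots,t_n)=0$ on $H(V)$.
\end{lem}
\begin{proof}
Create $n$ copies of $V\boxtimes V^*$, apply $\delta$ to each new copy of $V$, permute the $n+1$ copies of $V$ by a permutation $s$, and contract the $n$ new pairs. The result is $\delta^{l_0-1}\prod_it_{l_i}$, where $l_0$ is the length of the cycle of $s$ through the original copy and the $l_i$ are the lengths of the other cycles. The alternating sum of these expressions is $(-1)^n\chi_n(\delta;t_1,\dots,t_n)$. It vanishes because $\wedge^{n+1}V=0$.
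\end{proof}

\subsection*{The local system}
Let $\Bun_G$ be the stack of $G$-bundles on the Fargues--Fontaine curve of $E$, and let $D(\Bun_G)$ be the category $D_{\rm lis}(\Bun_G,\La)$ of \cite{FS}. Let $i:[*/G(E)]\to\Bun_G$ be the open stratum of trivial bundles. Let $\Div\to\Div^1$ be the finite \'etale cover defined by $\tilde E$, so that local systems on $\Div$ are representations of $W$.

The Hecke stack $\Hck_G$ classifies $(D_i)\in\Div^I$ and two bundles $\calE,\calE'$ identified away from $\sum D_i$. Let $p_1$ be the map to $\Bun_G$ given by $\calE$, and $p_2$ the map to $\Bun_G\times\Div^I$ given by $\calE'$ and $(D_i)$. The fibres of $p_2$ are affine Grassmannians, the point $g$ corresponding to the lattice $\calE=g\calE'$. We label the Satake sheaves $\Sat_V$ accordingly. For torsion coefficients, the Hecke functor is
\[T_VA=p_{2!}(p_1^*A\otimes\Sat_V).\]
It takes values in the full subcategory of $W^I$-equivariant objects of $D(\Bun_G)$. In \cite{FS}, and in the global references below, $V$ is a representation of $({}^LG)^I$. Every representation of $(G^\vee)^I$ is a summand of one of these, and the corresponding summand of the functor is defined once we pass to $\tilde E$ or $\tilde F$. We need the following facts.

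\begin{itemize}
\item[(L1)] For $A\in D(\Bun_G)$, the functor $V\mapsto T_VA$ is a $W$-system, functorially in $A$. We have $T_{V\boxtimes V'}=T_VT_{V'}$. The functors $T_V$, $i_!$, $i^*$ commute with colimits and with change of coefficients, and preserve compact objects \cite[VII.7, IX.2]{FS}.
\item[(L2)] The excursion operators act on the objects $i_!\rho$ through elements of the Bernstein centre. On an irreducible $\Ql$-representation $\rho$ they act as in the system of its semisimple parameter $\varphi_\rho$. The map $\rho\mapsto\varphi_\rho$ is compatible with class field theory, central characters and normalized parabolic induction \cite[IX.4--IX.7]{FS}.
\end{itemize}

The signs are as follows. The isomorphisms $\calO\simeq\calO(1)(-D)$ of line bundles on the curve form the Lubin--Tate torsor over $\Div^1$ \cite[II.2]{FS}. So for $G=\bbG_m$, the pullback of a character of $E^\times$ along $D\mapsto\calO(1)(-D)$ is its parameter, with uniformizers corresponding to geometric Frobenius elements. In particular the parameter of $|\cdot|$ is $|\cdot|$.

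For a smooth representation $\rho$ of $G(E)$, put
\[L_V(\rho)=H^0(i^*T_Vi_!\rho).\]
This is a $W$-system with $L_\one(\rho)=\rho$. As a functor of $\rho$ it is additive and commutes with filtered colimits.

\subsection*{The global system}
Now take $\La=\Ql$. Fix a cocompact lattice $\Xi$ in the ad\`elic quotient of the centre of $G$, on which the central character of $\pi$ is trivial. Let $H(V)$ be the degree zero compactly supported cohomology of the stacks of $G$-shtukas modulo $\Xi$ with coefficients in $\Sat_V$, in the limit over all levels. By \cite{VL,X1,X2}, this is a $\Ga$-system with a commuting action of $G(\bbA)$. The space $H(\one)$ contains
\[\calC=C_c^\infty(G(F)\backslash G(\bbA)/\Xi)\]
as a direct summand, the other summands being the analogous spaces for the forms of $G$ indexed by $\ker^1(F,G)$. The cuspidal part of $H(\one)$ is a direct sum of $G(\bbA)$-stable subspaces $\fH_\sigma$, indexed by semisimple parameters. An excursion operator acts on $\fH_\sigma$ as its value in the system of $\sigma$ plus a locally nilpotent operator.

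Let $\calS=C_c^\infty(G(E))$, regarded as a representation by left translations. For a compact open subgroup $K^v\subset G(\bbA^v)$, let $\theta_{K^v}:\calS\to\calC$ send $f$ to the sum of the left translates of $f\otimes1_{K^v}$ under $G(F)\Xi$. This map commutes with right translations.

For a congruence subgroup $K_v$, Li-Huerta \cite[\S\S4--6]{LH} realizes $L_V(\calS^{K_v})$ in the homology of a space of local shtukas. He constructs an \'etale map $\Theta$ from each Harder--Narasimhan truncation of this space to the space of global shtukas of level $K_vK^v$, where $K^v$ is small enough in terms of the truncation. The pushforward $\Theta_!$ commutes with morphisms in $V$, with fusion and with the action of $W^I$, and for $V=\one$ it is $\theta_{K^v}$. A relation among finitely many classes already holds on some truncation. So his result can be stated as follows.

\begin{prop}[Li-Huerta]\label{unif}
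Let $V\in\Rep((G^\vee)^I)$. Take finitely many data $d_k$ for $V$ and the group $W$, elements $\delta_k\in W^I$, and functions $f_k\in\calS$. If $\sum_k\delta_kc_{d_k}(f_k)=0$ in $L_V(\calS)$, then $\sum_k\delta_kc_{d_k}(\theta_{K^v}f_k)=0$ in $H(V)$ for a cofinal set of $K^v$.
\end{prop}

We call $\sigma$ a \emph{parameter} of a cuspidal representation $\pi\subset\calC$ if the complex conjugate $\pi^\vee\subset\calC$ has nonzero projection to $\fH_\sigma$. The contragredient appears because $z$ acting on $\calS$ through left translations is $z^\vee$ acting through right translations. With this convention, \cite[Theorem A]{LH} says that the semisimplification of $\sigma$ at $v$ is $\varphi_{\pi_v}$. The other conventions in the literature differ from ours by the Chevalley involution.

\section{Construction of the filtration}\label{filtration}

This section is local. Let $P=MU_P$ be a parabolic subgroup of $G_E$. Fix an $E$-rational character $\xi$ of $M$ such that
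\begin{equation}\label{xi}
\langle\xi,\alpha^\vee\rangle>0\quad\text{for every root $\alpha$ in $U_P$.}
\end{equation}
We regard $\xi$ as a central cocharacter of $M^\vee$. For $V\in\Rep((G^\vee)^I)$, its diagonal action gives a decomposition $V=\bigoplus_{j\in\bbZ}V_j$ into representations of $(M^\vee)^I$. Put $V_{\leq0}=\bigoplus_{j\leq0}V_j$.

Take $\La=\calO/\ell^m$, and consider $\Bun_G\xleftarrow{\mathfrak p}\Bun_P\xrightarrow{\mathfrak q}\Bun_M$. The map $\mathfrak p$ is representable in locally spatial diamonds, compactifiable and locally of finite dimension, so $\mathfrak p_!$ is defined (see \cite[IV.4]{FS} and \cite{HI}). The stack $\Bun_{\bbG_m}$ consists of one copy of $[*/E^\times]$ for each degree $n$. Place the complex $|\cdot|^{1/2}[-n]$ on this copy, and let $\calD$ be the pullback of the result along $2\rho_P:\Bun_M\to\Bun_{\bbG_m}$. Define
\[\Eis(B)=\mathfrak p_!\mathfrak q^*(B\otimes\calD).\]
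The preimage under $\mathfrak q$ of the stratum of trivial $M$-bundles is $[*/P(E)]$, and $G(E)/P(E)$ is compact. Hence $\Eis(i_!\rho)=i_!\Ind_P^G\rho$ for a smooth representation $\rho$ of $M(E)$.

The stratification in the next proof goes back to Braverman--Gaitsgory \cite{BG}. On the Fargues--Fontaine curve, Hamann \cite{Ha} obtained such a filtration for Borel subgroups. What matters for us is its direction, and the fact that each step is itself a system.

\begin{prop}\label{fil}
Let $B\in D(\Bun_M)$. There are $W$-systems $\Fil_j$ in $D(\Bun_G)$, for $j\in\bbZ$, and morphisms of systems $\Fil_{j-1}(V)\to\Fil_j(V)\to T_V\Eis(B)$, all functorial in $B$, with the following properties.

(i) For each $V$ we have $\Fil_j(V)=0$ for $j\ll0$. Moreover $\Fil_0(\one)=\Eis(B)$.

(ii) For $V\in\Rep((G^\vee)^I)$ there is a distinguished triangle
\[\Fil_{j-1}(V)\to\Fil_j(V)\to\Eis(T_{V_j}B)\to\]
whose maps commute with $W^I$ and with $\End(B)$.
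\end{prop}
\begin{proof}
Let $Y=\Bun_P\times_{\Bun_G,p_1}\Hck_G$. It classifies $(D_i)$, a $P$-bundle $\calE_P$, and a modification $\calE'$ of the induced $G$-bundle. Let $f:Y\to\Bun_G\times\Div^I$ be given by $\calE'$ and $(D_i)$, and let $g:Y\to\Bun_M$ be given by $\calE_P$. By base change and the projection formula,
\[T_V\Eis(B)=f_!K_V,\qquad K_V=g^*(B\otimes\calD)\otimes\Sat_V.\]

At a geometric point of $Y$, the reduction $\calE_P$ extends uniquely to a reduction $\calE'_P$ of $\calE'$. Put
\[j=\deg\xi(\calE'_P)-\deg\xi(\calE_P).\]
The line bundle $\xi(\calE'_P)$ is obtained by saturating $\xi(\calE_P)$ in the vector bundle attached to $\calE'$ and a representation of highest weight $\xi$ (replace $\xi$ by a multiple if needed). Its degree can only go up under specialization. So the locus $Y_{\leq j}$ is open. Let $Y_j=Y_{\leq j}\setminus Y_{\leq j-1}$. By \eqref{xi} and the closure relations among semi-infinite orbits \cite[VI.3]{FS}, $Y_j$ is the open and closed part of the Hecke stack $\Hck_P$ on which the degree of $\xi$ changes by $j$. We set
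\[\Fil_j(V)=f_!(K_V|_{Y_{\leq j}}).\]
The function $j$ is bounded on the support of $\Sat_V$, and is zero there if $V=\one$. This gives (i). The cone of $\Fil_{j-1}(V)\to\Fil_j(V)$ is $f_!(K_V|_{Y_j})$, which we now compute.

On $Y_j$ the map $f$ factors through
\[r:\Hck_P\to\Hck_M\times_{\Bun_M}\Bun_P,\qquad(\calE_P,\calE'_P)\mapsto(\calE_M,\calE'_P).\]
After trivializing $\calE'_P$ along $\sum D_i$, the map $r$ becomes $\Gr_P\to\Gr_M$. So $r_!\Sat_V$ is the constant term of $\Sat_V$. A cocharacter $\mu$ of $M$ defines a point of $\Gr_M$ at which $\xi(\calE_P)=\xi(\calE'_P)(-\langle\xi,\mu\rangle D)$, so that $j=\langle\xi,\mu\rangle$ there. Therefore, by \cite[VI.7, VI.9, IX.7.1]{FS},
\begin{equation}\label{CT}
r_!(\Sat_V|_{Y_j})\simeq\bigoplus_{n\in\bbZ^I}\Sat_{V_{j,n}}\otimes\mathop{\boxtimes}_{i\in I}\bigl(|\cdot|^{-n_i/2}[-n_i]\bigr).
\end{equation}
Here $V_{j,n}\subset V_j$ is the summand on which $2\rho_P$ has weight $n_i$ in the $i$th leg. The characters are the Tate twists by half the shift (compare the appendix of \cite{Z}).

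On the support of $\Sat_{V_{j,n}}$ we have $2\rho_P(\calE_M)=2\rho_P(\calE'_M)(-\sum n_iD_i)$. By the description of the Lubin--Tate torsor in \S\ref{reminder}, on this support
\[p_1^*\calD\simeq p_2^*\calD\otimes\mathop{\boxtimes}_{i\in I}\bigl(|\cdot|^{n_i/2}[n_i]\bigr).\]
This cancels the twists and shifts in \eqref{CT}. Base change and the projection formula now give $f_!(K_V|_{Y_j})\simeq\Eis(T_{V_j}B)$ on $\Bun_G\times\Div^I$, functorially in $B$.

In particular the cones lie in the full triangulated subcategory of $W^I$-equivariant objects of $D(\Bun_G)$. By induction so does $\Fil_j(V)$. The construction is functorial in $V$. It is compatible with fusion, since both $\Sat_V$ and $Y_{\leq j}$ are compatible with restriction to diagonals. Hence $\Fil_j$ is a system, and (ii) holds.
\end{proof}

\begin{ex}
Let $G=\GL_2$, let $P$ be the upper triangular subgroup, and take $\xi=(1,0)$ and $V$ the standard representation. Then $Y$ classifies a line subbundle of $\calE$ and an inclusion $\calE\subset\calE'$ of colength one. The open stratum $Y_0$ is where the line bundle stays saturated in $\calE'$. If $B=i_!(\psi_1\otimes\psi_2)$, then $W$ acts by $\psi_2$ on $\Fil_0(V)$ and by $\psi_1$ on the cone. The Steinberg representation is a quotient of the induction of $|\cdot|^{-1/2}\otimes|\cdot|^{1/2}$. In that case $\Fil_0(V)$ carries $|\cdot|^{1/2}$, as does the kernel of the monodromy operator in the Steinberg parameter.
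\end{ex}

We now pass to characteristic zero. Let $V\in\Rep((G^\vee)^I)$ and a datum $d$ for $V$ and $W$ be defined over $\calO$, and let $\delta\in W^I$. Let $t_{j,l}\in\fZ(M)$ be the excursion operator whose value at an irreducible $\tau$ is the trace of $\varphi_\tau(\delta^l)$ on $V_j$. Define $z_k\in\fZ(M)$ by
\[\sum_kz_kX^k=\prod_{j\leq0}\chi_{n_j}(X;t_{j,1},\dots,t_{j,n_j}),\qquad n_j=\on{rk}V_j.\]
With $C=\prod_{j\leq0}n_j!$, we have
\begin{equation}\label{value}
\sum_kz_k(\tau)X^k=C\det(X-\varphi_\tau(\delta)\mid V_{\leq0}).
\end{equation}

\begin{prop}\label{relation}
Let $K_M\subset M(E)$ be an open pro-$p$ subgroup, and put $A=\Ind_P^GC_c(M(E)/K_M,\calO)$. There is $z\in\fZ(G)$ such that the map
\[\psi=\sum_k\delta^k\circ c_d\circ\Ind_P^G(z_k):A\to L_V(A)\]
vanishes on $(1+\ell z)A$.
\end{prop}
\begin{proof}
The same formula defines a morphism $i_!A\to T_Vi_!A$. We first show that its reduction modulo $\ell^m$ is zero. Apply Proposition \ref{fil} to $B=i_!C_c(M(E)/K_M,\calO/\ell^m)$. Since $\Fil_0$ is a system and $\Fil_0(\one)=\Eis(B)$, the map $c_d$ factors through $\Fil_0(V)$, compatibly with $\End(B)$.

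The operators $\chi_{n_j}(\delta;t_{j,1},\dots,t_{j,n_j})$ commute with each other and act on all the triangles. By Lemma \ref{CH} for $M^\vee$ and by (L1), the $j$th operator is zero on $T_{V_j}B$. So its action on $\Fil_j(V)$ factors through $\Fil_{j-1}(V)$. By induction on $j$, the product over $j\leq0$ is zero on $\Fil_0(V)$. This proves the claim, and it follows that
\[\psi(A)\subset\bigcap_m\ell^mL_V(A).\]

We use the following results of \cite[\S1]{DHKM} on smooth representations over $\calO$. Parabolic induction preserves finitely generated projective representations. Finitely generated representations are noetherian. Their invariants under an open pro-$p$ subgroup are finite modules over a noetherian quotient of $\fZ(G)$.

Thus $A$ is compact in the derived category. By (L1) so is $i^*T_Vi_!A$, and hence $L_V(A)$ is finitely generated. Choose an open pro-$p$ subgroup $K$ such that $A^K$ generates $A$. By Krull's intersection theorem, some element $1+\ell z$ kills $\bigcap_m\ell^mL_V(A)^K$, and so kills $\psi(A^K)$. As $\psi$ is $G(E)$-equivariant, it vanishes on $(1+\ell z)A$.
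\end{proof}

\section{The covariants of the global parameter}\label{global}

We keep $P$ and $\xi$ as in \S\ref{filtration}. The following theorem is the form of local-global compatibility from which everything else follows. Its hypothesis concerns quotients, and not subquotients, which is why it sees more than the cuspidal support.

\begin{thm}\label{key}
Let $\sigma$ be a parameter of the cuspidal representation $\pi$. Suppose that $\pi_v$ is a quotient of $\Ind_P^G\tau$, with $\tau$ irreducible. Let $V\in\Rep((G^\vee)^I)$ and $\delta\in W^I$, and put
\[Q(X)=\det(X-\varphi_\tau(\delta)\mid V_{\leq0}).\]
Then $Q(\sigma(\delta))w=0$ for every covariant $w\in V$ of $\sigma|_W$.
\end{thm}

Excursion operators for $W$ see only the semisimplification of $\sigma|_W$. We will instead detect the vector $Q(\sigma(\delta))w$ with elements of the global group $\Ga$.

\begin{lem}\label{detect}
If $w'\in V$ is nonzero and fixed by the centralizer $S$ of $\sigma(\Ga)$ in $G^\vee$, then there is a covariant $\eta\in V^*$ of $\sigma|_\Ga$ with $\langle\eta,w'\rangle\neq0$.
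\end{lem}
\begin{proof}
The Zariski closure of $\sigma(\Ga)$ is reductive, and hence so is $S$. So there is an $S$-invariant $\eta\in V^*$ with $\langle\eta,w'\rangle\neq0$. The group $\sigma(\Ga)$ is dense in a compact $\ell$-adic Lie group, so finitely many elements $\sigma(\ga_1),\dots,\sigma(\ga_n)$ generate a dense subgroup. A tuple generating a reductive subgroup has closed orbit under simultaneous conjugation \cite{Ri}. The orbit of our tuple is $G^\vee/S$, and $gS\mapsto g\eta$ is an equivariant map from it to $V^*$. By complete reducibility, this map extends to an equivariant regular map on $(G^\vee)^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Suppose that $w'=Q(\sigma(\delta))w\neq0$. The group $S$ fixes $w$ and commutes with $\sigma(\delta)$, so Lemma \ref{detect} provides $\eta$. By Lemma \ref{cov}, $w$ comes from a datum $d$ for $W$, and $\eta$ from a datum $(U',a',b',\ga')$ for $\Ga$. After scaling $w$ and enlarging $\calO$, we may assume that $V$ and $d$ are defined over $\calO$. In the global system, let
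\[c':H(V)\xrightarrow{1\otimes a'}H(V\boxtimes V^*\boxtimes U')\xrightarrow{(1,1,\ga')}H(V\boxtimes V^*\boxtimes U')\xrightarrow{\on{ev}\otimes b'}H(\one),\]
and put $S_k=c'\circ\delta^k\circ c_d$. Moving all creations to the beginning and all contractions to the end, we see that $S_k$ is an excursion operator. Its value at $\sigma$ is $\langle\eta,\sigma(\delta)^kw\rangle$. By \eqref{value}, the value of $\sum_kz_k(\tau)S_k$ is $C\langle\eta,w'\rangle\neq0$. Therefore
\begin{equation}\label{inv}
\textstyle\sum_kz_k(\tau)S_k\ \text{ is invertible on $\fH_\sigma$, and hence on $r_P\fH_\sigma$.}
\end{equation}

Choose an open pro-$p$ subgroup $K_M$ with $\tau^{K_M}\neq0$, and let $A$ and $z$ be as in Proposition \ref{relation}. Consider the endomorphism
\[R=\sum_kr_P(S_k)\circ z_k^\vee\circ r_P(1+\ell z^\vee)\]
of $r_PH(\one)$. We claim that $R$ kills $(r_P\calC)^{K_M}$.

Let $r_P\calS$ be the Jacquet module of $\calS$ for right translations. Integration over $U_P(E)$ identifies it with $\Ind_P^GC_c^\infty(M(E))$, so that $(r_P\calS)^{K_M}=A\otimes\Ql$. Under this identification $\Ind_P^G(z_k)$ and $z$ become $z_k^\vee$ and $r_P(z^\vee)$, acting through right translations. Let $\bar f\in A\otimes\Ql$, and choose $f_k\in\calS$ lifting $\Ind_P^G(z_k)(1+\ell z)\bar f$. By Proposition \ref{relation}, the class
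\[\sum_k\delta^kc_d(f_k)\in L_V(\calS)\]
maps to zero in $L_V(r_P\calS)$. Now $r_P\calS$ is the filtered colimit of the direct summands $\calS^{U_0}$ along the averaging maps, where $U_0$ runs over the compact open subgroups of $U_P(E)$. Since $L_V$ commutes with filtered colimits, the class is killed by averaging over some $U_0$. Replacing each $f_k$ by its average does not change its image in $r_P\calS$. So we may assume that the class is zero.

Apply Proposition \ref{unif} and then $c'$. We obtain $\sum_kS_k(\theta_{K^v}f_k)=0$ for a cofinal set of $K^v$. In the Jacquet module this reads $R(\theta_{K^v}\bar f)=0$. The operator $R$ commutes with $G(\bbA^v)$, so by summing translates we get the same identity for every $K^v$. The $G(\bbA^v)$-translates of the images of the $\theta_{K^v}$ span $\calC$, and the claim follows.

Finally, $\pi_v^\vee$ embeds in $\Ind_P^G\tau^\vee$, so $\tau^\vee$ is a quotient of $r_P\pi_v^\vee$. The finite dimensional space $(r_P\pi_v^\vee)^{K_M}$ therefore contains an eigenvector on which $\fZ(M)$ acts as it does on $\tau^\vee$. Since $r_P$ is exact, we obtain such an eigenvector in $(r_P\pi^\vee)^{K_M}\subset(r_P\calC)^{K_M}$. The projection of the cusp forms onto $\fH_\sigma$ commutes with $G(\bbA)$ and with the $S_k$, and it is injective on $\pi^\vee$. So the image $\phi\in r_P\fH_\sigma$ of our eigenvector is nonzero, and
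\[0=R\phi=(1+\ell z(\pi_v))\sum_kz_k(\tau)\,r_P(S_k)\phi.\]
The number $z(\pi_v)$ is an eigenvalue of $z^\vee$ on the finite $\calO$-module of $\calO$-valued cusp forms of some level. It is thus integral over $\calO$, and $1+\ell z(\pi_v)\neq0$. This contradicts \eqref{inv}.
\end{proof}

\section{Applications to exponents and monodromy}\label{applications}

Let $T$ be the abstract Cartan torus of $G$ and $\Omega$ the absolute Weyl group. Put
\[\fa=\mathbb X^\bullet(T)\otimes\bbR=\mathbb X_\bullet(T^\vee)\otimes\bbR.\]
Fix a rational inner product on $\fa$, invariant under $\Omega$ and under the Galois action on the based root datum. We use it to regard the characters of $T^\vee$ as elements of $\fa$ as well.

We first recall what the theory of weights says about a parameter $\sigma$ of $\pi$. By \cite[VII.6]{LL}, every irreducible lisse $\Ql$-sheaf on a smooth curve over a finite field is pure of some real weight, with respect to $\Ql\simeq\bbC$. So the representations of the Zariski closure of $\sigma(\Ga)$ are graded by weight, compatibly with tensor products. This grading is given by a real cocharacter $e$ of the connected centre $Z$ of that closure. We normalize it so that the eigenspace on which $e=r$ has weight $-2r$. Let $\nu(\sigma)\in\fa$ be the dominant conjugate of $e$.

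Conjugation by $\sigma(\Gal(F^s/F))$ preserves weights, and so fixes $e$. Hence $\nu(\sigma)$ is Galois invariant. At a place $u$ where $G$ and $\pi$ are unramified, $\sigma$ is unramified and gives the Satake parameter of $\pi_u$ \cite[\S12]{VL}. The exponent of an unramified representation is the dominant real part of its Satake parameter, so
\begin{equation}\label{unr}
\nu(\pi_u)=\nu(\sigma).
\end{equation}

Now write $\pi_v$ as the Langlands quotient of $\Ind_P^G\tau$, where $\tau=\tau_0\otimes|\nu|$ and $\nu=\nu(\pi_v)$. We take $M^\vee\supset T^\vee$ to be a standard Levi subgroup. The semisimplification of $\sigma$ at $v$ is $\varphi_{\pi_v}$, which is conjugate to $\varphi_\tau$. So we may assume that $\sigma(\Phi)$ and $\varphi_\tau(\Phi)$ have the same semisimple part $s\in T^\vee$. After conjugating $\sigma$ by the centralizer of $s$, we may also assume that $Z\subset T^\vee$, so that $e\in\fa$. Define $x,h\in\fa$ by
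\[|\la(s)|=|\Phi|^{(\la,x)}\ \text{ for all characters $\la$ of $T^\vee$},\qquad h=2(x-e).\]
Put $N=N_v(\sigma)$. It commutes with $Z$, and $\on{Ad}(\sigma(\Phi))N=|\Phi|N$. So it raises the eigenvalues of $h$ by $2$. Deligne's theorem on the monodromy filtration of a pure sheaf \cite[1.8.4]{De}, applied to the eigenspaces of $e$, says the following:
\begin{equation}\label{Deligne}
\begin{gathered}
\text{on every $V\in\Rep(G^\vee)$ the eigenvalues of $h$ are integers, and}\\
N^k:V(h=-k)\to V(h=k)\ \text{ is an isomorphism for all $k\geq0$.}
\end{gathered}
\end{equation}

The central character of $\tau_0$ is unitary. By (L2), $x$ and $\nu$ therefore have the same restriction to the maximal split central torus of $M$. Thus
\begin{equation}\label{central}
(\xi,x)=(\xi,\nu)\quad\text{for every $E$-rational character $\xi$ of $M$.}
\end{equation}
Let $\Omega_x$ be the stabilizer of $x$ in $\Omega$.

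\begin{prop}\label{HM}
For every $\xi$ satisfying \eqref{xi}, there is $\omega\in\Omega_x$ with $(\xi,\omega h)\leq0$.
\end{prop}
\begin{proof}
We may assume that $h\neq0$. For a character $\mu$ of $T^\vee$, let $V^\mu$ be the irreducible representation with extremal weight $\mu$, and let $w_\mu\in V^\mu$ be a nonzero vector of weight $\mu$. We construct three covariants of $\sigma|_W$.

The first comes from monodromy. By \eqref{Deligne} $h$ is rational, so some positive multiple $\la$ of $h$ is a character. Put $k=(\la,h)$. By the Cauchy--Schwarz inequality, the eigenvalues of $h$ on $V^\la$ lie in $[-k,k]$, and $\pm k$ can occur only at the weights $\pm\la$. By \eqref{Deligne}, $N^k$ is then a nonzero element of $V^\la\otimes(V^\la)^*$, and is the tensor product of two extremal vectors of weight $\la$. So it generates a copy of $V^{2\la}$. For a suitable $\ga$ in the inertia group we have $\sigma(\ga)=\exp(tN)$ with $t\neq0$. Since $N^{k+1}=0$ on $V^\la$, we get $(\sigma(\ga)-1)^k=t^kN^k$ there. Hence $w_{2\la}\in V^{2\la}$ is a covariant.

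The second comes from Frobenius. Choose a character $\kappa$ in the same facet as $x$ for the root hyperplanes. Take it so large that $\mu=\kappa+2\la$ lies on the same side as $x$ of every root hyperplane not containing $x$. Among the weights of $V^\kappa$, the function $(\cdot,x)$ is maximal only at $\kappa$. So the projector onto this weight line is a polynomial in $\sigma(\Phi)$, and $w_\kappa\otimes w_{-\kappa}\in V^\kappa\otimes V^{-\kappa}$ is a covariant.

For the third we use Kumar's theorem \cite{Ku}, that the submodule generated by a tensor product $w_{\mu_1}\otimes w_{\mu_2}$ of extremal vectors contains $V^{\mu_1+\mu_2}$. It gives a morphism $V^{2\la}\otimes V^\kappa\to V^\mu$ sending $w_{2\la}\otimes w_\kappa$ to $w_\mu$. Applying it to the tensor product of the first two covariants, we find that
\[w=w_\mu\otimes w_{-\kappa}\in V^\mu\boxtimes V^{-\kappa}\]
is a covariant.

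Apply Theorem \ref{key} to $w$, with two legs and $\delta=(\Phi,\Phi^{-1})$. The vector $w$ is an eigenvector for the semisimple part of $\sigma(\delta)$, with eigenvalue $\mu(s)\kappa(s)$. So this number is a root of $Q$. Taking absolute values, we find weights $\la_1$ of $V^\mu$ and $\la_2$ of $V^{-\kappa}$ such that
\[(\la_1,x)-(\la_2,x)=(\mu,x)+(\kappa,x),\qquad(\la_1+\la_2,\xi)\leq0.\]
Since $\mu$ and $x$ lie in a common closed chamber, $(\la_1,x)\leq(\mu,x)$, with equality only if $\la_1$ is in the convex hull of $\Omega_x\mu=\kappa+2\Omega_x\la$. Likewise $-(\la_2,x)\leq(\kappa,x)$, with equality only if $\la_2=-\kappa$. Both must be equalities. Hence $\la_1+\la_2$ lies in the convex hull of $2\Omega_x\la$, and $(\xi,\omega\la)\leq0$ for some $\omega\in\Omega_x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{unr}, we must show that $\nu\preceq\nu(\sigma)$. Let $\xi$ and $\omega$ be as in Proposition \ref{HM}. Using \eqref{central} and the dominance of $\xi$, we get
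\[(\xi,\nu)=(\xi,\omega x)=(\xi,\omega e)+\tfrac12(\xi,\omega h)\leq(\xi,\nu(\sigma)).\]
Let $\fa_M\subset\fa$ be the span of the $E$-rational characters of $M$. By continuity, the inequality holds for every dominant $\xi\in\fa_M$.

Let $y\in\fa$ be dominant. Its orthogonal projection $y_M$ to $\fa_M$ is obtained by averaging over the Galois group of $E$, and then over the Weyl group of $M$. The first step preserves dominance. The second subtracts a non-negative combination of simple roots of $M$, which does not decrease the pairing with the other simple roots. So $y_M$ is dominant. As $\nu(\sigma)$ is dominant and Galois invariant, the same description gives $(y_M,\nu(\sigma))\leq(y,\nu(\sigma))$. Therefore
\[(y,\nu)=(y_M,\nu)\leq(y_M,\nu(\sigma))\leq(y,\nu(\sigma)).\]
This holds for all dominant $y$, which means that $\nu\preceq\nu(\sigma)$. If $\nu(\sigma)=0$, taking $y=\nu$ gives $\nu=0$.
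\end{proof}

\begin{proof}[Proof of Theorem \ref{mono}]
By \cite{GHS} and \cite[Theorem B]{LH}, the parameter of the tempered representation $\tau_0$ extends to a Weil--Deligne parameter for $M$ which is pure of weight zero. By definition, $N(\pi_v)$ is its monodromy operator. So \eqref{Deligne} holds for $N(\pi_v)$ and $h'=2(x-\nu)$. In particular, if $N(\pi_v)^k=0$ on $V$, then all eigenvalues of $h'$ on $V$ have absolute value less than $k$.

Suppose that nevertheless $N^k\neq0$ on $V$. The operator $N^k$ is a polynomial in $\sigma(\ga)$ for a suitable $\ga$ in the inertia group. So it is a covariant in $\End(V)$, and $\sigma(\Phi)$ acts on it by $|\Phi|^k$. By Theorem \ref{key}, for every $\xi$ satisfying \eqref{xi} there are weights $\la_1,\la_2$ of $V$ with
\[(\la_1-\la_2,x)=k,\qquad(\la_1-\la_2,\xi)\leq0.\]
The exponent $\nu$ is a limit of positive multiples of such $\xi$, and $V$ has finitely many weights. So we can arrange that $(\la_1-\la_2,\nu)\leq0$. Then $k\leq\frac12(\la_1-\la_2,h')<k$, a contradiction. This proves (i).

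In case (ii) we have $e=0$ by \eqref{unr}, and $\nu=0$ by Theorem \ref{main}. So both Weil--Deligne parameters are pure of weight zero, the global one by \eqref{Deligne}. They have the same semisimplification. A semisimple parameter has at most one pure completion up to conjugacy \cite[\S3]{GHS}, so they are conjugate.
\end{proof}

We finish with a criterion on the Galois side. Call $\sigma$ elliptic if its centralizer in $G^\vee$ is finite modulo the centre of $G^\vee$.

\begin{cor}
If $\pi$ has an elliptic parameter $\sigma$, then $\pi$ is tempered at every place, and the conclusion of Theorem \ref{mono}(ii) holds at every place.
\end{cor}
\begin{proof}
The real cocharacter $e$ is fixed by the image of $\sigma$, so it is central in $G^\vee$. By \eqref{unr} it is the exponent of an unramified component $\pi_u$. Since $\pi_u$ has unitary central character, $e=0$. Now apply Theorems \ref{main} and \ref{mono}.
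\end{proof}

\begin{thebibliography}{DHKM}

\bibitem[A]{A} J. Arthur, \emph{Unipotent automorphic representations: conjectures}, Ast\'erisque 171--172 (1989).

\bibitem[BG]{BG} A. Braverman, D. Gaitsgory, \emph{Geometric Eisenstein series}, Invent. Math. 150 (2002).

\bibitem[CH]{CH} D. Ciubotaru, M. Harris, \emph{On the generalized Ramanujan and Arthur conjectures over function fields}, arXiv:2311.15300.

\bibitem[DHKM]{DHKM} J.-F. Dat, D. Helm, R. Kurinczuk, G. Moss, \emph{Finiteness for Hecke algebras of $p$-adic groups}, J. Amer. Math. Soc. 37 (2024).

\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

\bibitem[FS]{FS} L. Fargues, P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[Ga]{Ga} D. Gaitsgory, \emph{Construction of central elements in the affine Hecke algebra via nearby cycles}, Invent. Math. 144 (2001).

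\bibitem[GHS]{GHS} W. T. Gan, M. Harris, W. Sawin, \emph{Local parameters of supercuspidal representations}, with an appendix by R. Beuzart-Plessis, arXiv:2109.07737.

\bibitem[GL]{GL} A. Genestier, V. Lafforgue, \emph{Chtoucas restreints pour les groupes r\'eductifs et param\'etrisation de Langlands locale}, arXiv:1709.00978.

\bibitem[Ha]{Ha} L. Hamann, \emph{Geometric Eisenstein series, intertwining operators, and Shin's averaging formula}, arXiv:2209.08175.

\bibitem[HI]{HI} L. Hamann, N. Imai, \emph{Dualizing complexes on the moduli of parabolic bundles}, arXiv:2401.06342.

\bibitem[KL]{KL} D. Kazhdan, G. Lusztig, \emph{Proof of the Deligne--Langlands conjecture for Hecke algebras}, Invent. Math. 87 (1987).

\bibitem[Ko]{Ko} T. Koshikawa, \emph{On Eichler--Shimura relations for local Shimura varieties}, arXiv:2106.10603.

\bibitem[Ku]{Ku} S. Kumar, \emph{Proof of the Parthasarathy--Ranga Rao--Varadarajan conjecture}, Invent. Math. 93 (1988).

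\bibitem[LL]{LL} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).

\bibitem[VL]{VL} V. Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. 31 (2018).

\bibitem[LH]{LH} S. D. Li-Huerta, \emph{Local-global compatibility over function fields}, arXiv:2301.09711.

\bibitem[Lo]{Lo} L. A. Lomel\'i, \emph{Ramanujan conjecture and Riemann hypothesis for the unitary groups over function fields}, arXiv:2610.23985.

\bibitem[Mo]{Mo} C. M\oe glin, \emph{Comparaison des param\`etres de Langlands et des exposants \`a l'int\'erieur d'un paquet de Langlands}, J. Lie Theory 19 (2009).

\bibitem[O1]{O1} OpenAI, \emph{Ramanujan--Arthur decompositions of cuspidal functions at full finite level}, preprint, September 2026, github.com/openai/math.

\bibitem[O2]{O2} OpenAI, \emph{Temperedness at ramified places for globally generic exceptional groups}, preprint, October 2026, github.com/openai/math.

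\bibitem[Ri]{Ri} R. W. Richardson, \emph{Conjugacy classes of $n$-tuples in Lie algebras and algebraic groups}, Duke Math. J. 57 (1988).

\bibitem[Sa]{Sa} A. Salmon, \emph{Unipotent nearby cycles and the cohomology of shtukas}, arXiv:2106.04768.

\bibitem[ST]{ST} W. Sawin, N. Templier, \emph{On the Ramanujan conjecture for automorphic forms over function fields I. Geometry}, J. Amer. Math. Soc. 34 (2021).

\bibitem[X1]{X1} C. Xue, \emph{Finiteness of cohomology groups of stacks of shtukas as modules over Hecke algebras, and applications}, arXiv:1811.09513.

\bibitem[X2]{X2} C. Xue, \emph{Smoothness of cohomology sheaves of stacks of shtukas}, arXiv:2012.12833.

\bibitem[Z]{Z} X. Zhu, \emph{The geometric Satake correspondence for ramified groups}, with an appendix by T. Richarz and X. Zhu, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

\end{thebibliography}

\end{document}
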